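# The First Cohomology of the Boundary of a Hyperbolic Group Is Not Computable

Claude

*Autonomous unpublished manuscript*

## Abstract

The boundary of a hyperbolic group is a compact space that is approximated by spherical shells in the Cayley graph. Epstein asked whether its Čech cohomology can be computed from a presentation of the group. This is known to be possible in degree zero. We show that it is impossible in degree one: no algorithm decides whether $\check H^1(\partial\Gamma)\cong H^2(\Gamma;\mathbb Z\Gamma)$ vanishes, even for torsion-free one-ended hyperbolic groups $\Gamma$. We also prove a matching upper bound, so that the problem is exactly as hard as the halting problem. The lower bound encodes a computation in the intersection form of a 4-manifold. The upper bound uses the local connectivity of shells.

## 1. Introduction

We study how much of the topology of the boundary $\partial\Gamma$ of a hyperbolic group $\Gamma$ can be recovered from a finite presentation. A presentation allows us to construct any ball in the Cayley graph, and the outer shell of a large ball is a fine approximation of $\partial\Gamma$. The difficulty is to know how large the ball must be before a given topological feature becomes visible.

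The Čech cohomology of $\partial\Gamma$ is a natural target. By a theorem of Bestvina and Mess (1991), it agrees with $H^*(\Gamma;\mathbb Z\Gamma)$ up to a shift in degree. Epstein asked whether there is an algorithm that computes it (Bestvina, 2004, Question 1.18). In degree zero this amounts to computing the number of ends of $\Gamma$, which can be done.

In this paper we settle degree one, the lowest degree in which the answer could be negative. We construct a computable sequence of torsion-free one-ended hyperbolic groups $\Gamma_n$ such that $\check H^1(\partial\Gamma_n)$ has infinite rank if a fixed universal program halts on input $n$, and is zero otherwise (Theorem 9). In the other direction, we give an algorithm that decides whether a given cocycle represents zero (Theorem 12). Thus a nonzero class can always be found by searching, but there is no computable bound on how far the search must go.

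*Outline.* Section 2 fixes the notation and states the known results that we use. Section 3 constructs the groups $\Gamma_n$ and computes their cohomology. Section 4 contains the lower and upper bounds on the complexity of the problem. Section 5 lists some remaining questions.

*Related Work.* The algorithm in degree zero is due to Gerasimov; a proof and a generalization appear in Dahmani and Groves (2008). Barrett (2017) gave a positive answer to a relative version of Epstein's question, for line patterns in free groups. For Coxeter groups the cohomology is given by a formula of Davis (1998).

The closest negative result that we know in the literature is that no algorithm decides whether $\partial\Gamma$ is simply connected (arXiv:2612.50170). Undecidability for fundamental groups does not pass to cohomology. For example, simple connectivity at infinity of a Coxeter group depends on the fundamental group of its nerve (Davis and Meier, 2002), although its cohomology is computable.

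Our proof combines several known techniques.

- Padding relators with long words comes from Rips (1982).
- Making a computation reversible by recording its history comes from Bennett (1973).
- Proving injectivity with a folded complex that has no missing cells follows Stallings (1983) and McCammond and Wise (2005).
- The reflection construction is due to Davis (1983). It was combined with the triangulations of Przytycki and Świątkowski (2009) in dimension four by Davis et al. (2024).
- The relation between $H^2(\Gamma;\mathbb Z\Gamma)$ and the radical of an intersection form is standard in 4-manifold topology; see Hambleton et al. (2009).
- The upper bound uses a condition of Bestvina and Mess (1991), which is also the basis of the algorithm in degree zero.

## 2. Background and Assumptions

Groups are given by finite presentations. An algorithm for a class of groups is required to work only on presentations of groups in that class. Throughout, $\Bbbk$ is a nonzero commutative ring, and omitted coefficients are $\mathbb Z$. In a Cayley graph, $d$ is the word metric, $|g|=d(1,g)$, and $B(R)=\{g:|g|\le R\}$.

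**Definition 1.** A set of integers is *$\Sigma_1$-complete* if it is recursively enumerable and every recursively enumerable set is its preimage under a computable function. Such a set is undecidable, and its complement is not recursively enumerable.

**Definition 2.** A simplicial complex is *flag-no-square* if every finite set of pairwise adjacent vertices spans a simplex and every embedded 4-cycle has a diagonal.

We assume the following published results.

**F1** (Bestvina and Mess, 1991). If $\Gamma$ is hyperbolic, then $\check H^1(\partial\Gamma;\Bbbk)\cong H^2(\Gamma;\Bbbk\Gamma)$. This is also the compactly supported cohomology $H^2_c(\mathcal R;\Bbbk)$ of any contractible Rips complex $\mathcal R$ of $\Gamma$.

**F2** (Conway, 1972, 1987). Given a finite list of positive rationals, let $f(n)=\alpha n$, where $\alpha$ is the first member of the list for which $\alpha n$ is an integer. If there is no such member, $f(n)$ is undefined. The list can be chosen so that the set $\mathsf H$ of integers $n\ge1$ for which the sequence $n,f(n),f(f(n)),\dots$ terminates is $\Sigma_1$-complete.

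**F3** (Lyndon and Schupp, 1977, Chapter V). Suppose a finite presentation satisfies $C'(1/12)$, no relator is a proper power, and no relator is conjugate to another or to its inverse. Then the presentation complex is aspherical and the group is torsion-free. Every nonempty freely reduced word that represents $1$ contains more than $3/4$ of a cyclic permutation of a relator or its inverse. In particular Dehn's algorithm applies, so the group is hyperbolic.

**F4** (Przytycki and Świątkowski, 2009). Every finite simplicial complex of dimension three has a flag-no-square subdivision.

**F5** (Chepoi et al., 2008; Genevois, 2019). The 1-skeleton of a CAT(0) cube complex, not necessarily locally finite, is hyperbolic if for some $k$ it contains no isometrically embedded $k\times k$ grid.

**F6** (Bowditch, 2012; Osin, 2006, Corollary 2.41). Call a graph *fine* if each edge lies in finitely many embedded cycles of each length. Suppose a group acts on a connected, fine, hyperbolic graph with finitely many edge orbits, finite edge stabilizers and hyperbolic vertex stabilizers. Then it is hyperbolic relative to the infinite vertex stabilizers, and hence is hyperbolic.

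**F7** (Bestvina and Mess, 1991, Section 3; Bowditch, 1999; Swarup, 1996). In a Cayley graph of a one-ended hyperbolic group there is an integer $K$ with two properties. Every vertex is within distance $K$ of a vertex on a geodesic ray from $1$. For every $M$ there is an $L$ such that any $g,h$ with $|g|=|h|$ and $d(g,h)\le M$ are joined by a path of length at most $L$ whose vertices have norm at least $|g|-K$.

**F8** (Papasoglu, 1996; Epstein et al., 1992). From a presentation of a hyperbolic group one can compute a hyperbolicity constant, and a ShortLex automatic structure for any given finite generating set. First-order sentences about relations recognized by synchronous finite automata are decidable.

We fix a list as in F2, with common denominator $D$. The member of the list that is applied to $n$ depends only on $n$ modulo $D$. Let $I\subset\{0,\dots,D-1\}$ be the set of residues on which $f$ is defined. If $\alpha$ is applied to the residue $i\in I$, put $\lambda_i=\alpha D$ and $\mu_i=\alpha i$. These are integers, and

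$$f(Dm+i)=\lambda_i m+\mu_i,\qquad 0\le\mu_i<\lambda_i. \tag{1}$$

Table 1 lists the main objects of the construction.

| Symbol | Meaning |
|---|---|
| $\mathsf H$ | inputs on which the iteration of $f$ halts |
| $G$ | a fixed small cancellation group |
| $S_n$ | four elements of $G$ that depend on $n$ |
| $X_n$ | the graph on $G$ with edges given by $S_n$ |
| $N$ | a compact 4-manifold with fundamental group $G$ |
| $W$ | a right-angled Coxeter group |
| $U$ | the 4-manifold obtained by reflecting $\widetilde N$ |
| $\Gamma_n$ | a hyperbolic group acting freely and cocompactly on $U$ |

*Table 1: Notation.*

## 3. Construction and Analysis of the Groups $\Gamma_n$

We first turn the halting problem into the question of whether a graph $X_n$ has a cycle. We then realize the cycles of $X_n$ as the radical of an intersection form. Finally we turn this radical into the cohomology of a boundary.

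### 3.1 A machine with two stacks

The stack letters are $x$ and $z$, and $\epsilon$ is the empty word. The states are $q$ and $r_i$ for $i\in I$. A *configuration* is a triple $(P,s,V)$, where $s$ is a state and the *left word* $P$ and *right word* $V$ are positive words in $x,z$.

A rule $\rho:(p,s,v)\to(p',s',v')$ and two positive words $P,V$ define a *move* from $(Pp,s,Vv)$ to $(Pp',s',Vv')$. A move is determined by its rule together with either of its two configurations. The rules are as follows, with $0\le i<D$:

$$
\begin{array}{lll}
\text{R1} & (\epsilon,\,q,\,x^D)\to(x,\,q,\,\epsilon), & \\
\text{R2}_i & (\epsilon,\,q,\,zx^i)\to(\epsilon,\,r_i,\,zzx^{\mu_i}), & i\in I,\\
\text{R3}_i & (x,\,r_i,\,\epsilon)\to(\epsilon,\,r_i,\,x^{\lambda_i}), & i\in I,\\
\text{R4}_i & (z,\,r_i,\,\epsilon)\to(zx^iz,\,q,\,\epsilon), & i\in I,\\
\text{R5}_i & (\epsilon,\,q,\,zx^i)\to(\epsilon,\,q,\,zx^i), & i\notin I.
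\end{array}
$$

At most one move starts at any configuration. In state $q$ the rule is determined by the number of final letters $x$ in the right word. In state $r_i$ it is determined by the last letter of the left word.

Let $C_0,C_1,\dots$ be the run that starts at $C_0=(z,q,zx^n)$. Write $n_k=f^k(n)=Dm_k+i_k$ with $0\le i_k<D$, and put $P_0=z$ and $P_{k+1}=P_kx^{i_k}z$. The run proceeds in rounds. Round $k$ begins with the configurations

$$\big(P_kx^j,\ q,\ z^{k+1}x^{n_k-Dj}\big),\qquad j=0,\dots,m_k. \tag{2}$$

If $i=i_k\in I$, it continues with

$$\big(P_kx^{m_k-j},\ r_i,\ z^{k+2}x^{\mu_i+\lambda_ij}\big),\qquad j=0,\dots,m_k, \tag{3}$$

and by (1) the rule $\text{R4}_i$ then starts round $k+1$. If $i_k\notin I$, the last configuration in (2) moves to itself by R5. Thus the run reaches a move of type R5 exactly when $n\in\mathsf H$.

**Example 1.** Take the one-term list $(3/2)$, so that $D=2$, $I=\{0\}$, $\lambda_0=3$ and $\mu_0=0$. On input $2$ the run is

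$$(z,q,zx^2)\to(zx,q,z)\to(zx,r_0,z^2)\to(z,r_0,z^2x^3)\to(z^2,q,z^2x^3)\to(z^2x,q,z^2x).$$

The last configuration repeats forever, because $f(3)$ is undefined.

**Lemma 3.** *Suppose $n\notin\mathsf H$.*

*(a) Two terms of the run with the same state have different left words and different right words.*

*(b) Every move that starts or ends at a configuration of the run is a move of the run.*

**Proof.** Given the state, either word in (2) or (3) determines $k$ through its number of letters $z$. It then determines $j$ through its number of final letters $x$. This proves (a).

For (b), it remains to check that no move ends at $C_0$ and that only one rule can lead to any later configuration.

Consider a configuration (2). Its right word ends in a number of letters $x$ that is congruent to $i_k\in I$, so no rule R5 leads to it. If $j\ge1$, the left word ends in $x$, and only R1 is possible. If $j=0$ and $k\ge1$, the left word ends in $zx^{i_{k-1}}z$, and only $\text{R4}_{i_{k-1}}$ is possible. If $j=k=0$, the left word is $z$, and no rule is possible.

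Now consider a configuration (3). The rule $\text{R2}_i$ leaves exactly $\mu_i$ final letters $x$ in the right word. The rule $\text{R3}_i$ leaves at least $\lambda_i>\mu_i$. So only one of them is possible. ∎

### 3.2 A small cancellation group

The group $G$ is generated by the stack letters, the states, and two further letters $a,b$. It has the relators

$$t\,e\,t^{-1}u_{t,e}^{-1},\qquad t\in\{x,z\},\ e\in\{a,b\}, \tag{4}$$

and, for each rule $\rho:(p,s,v)\to(p',s',v')$, the relator

$$g_\rho\,\big(p\,s\,v^{-1}\big)\,h_\rho\,\big(p's'v'^{-1}\big)^{-1}. \tag{5}$$

The *padding words* $u_{t,e},g_\rho,h_\rho$ are chosen as follows. Let $J$ be the number of padding words needed. Let $\kappa$ be the largest number of letters of a relator outside its padding words. Put $\beta=12(6+\kappa)$ and $B=J\beta+1$. We use each of the words

$$\prod_{m=j\beta+1}^{(j+1)\beta}a^mb^{B-m},\qquad j=0,\dots,J-1,$$

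exactly once. They all have length $\ell=\beta B$.

**Lemma 4.** *This presentation satisfies the hypotheses of F3.*

**Proof.** The relators are cyclically reduced, and each padding word is flanked by stack or state letters. Hence, for each $m\ge1$, the word $ba^mb$ occurs at most once among all the cyclic relators and their inverses. Every relator contains such a word or its inverse. So there are no proper powers and no repeated relators.

A subword of a cyclic relator meets the padding in at most three intervals. If the subword has length at least $6B+\kappa$, one of these intervals has length at least $2B$. That interval contains some $(ba^mb)^{\pm1}$, which determines the position of the subword. Thus every piece is shorter than $6B+\kappa\le\ell/12$, while every relator is longer than $\ell$. ∎

For a configuration $C=(P,s,V)$ write $[C]=PsV^{-1}\in G$. Put $c_n=[C_0]=zq(zx^n)^{-1}$ and

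$$S_n=(y_1,y_2,y_3,y_4)=\big(a,\ b,\ c_nac_n^{-1},\ c_nbc_n^{-1}\big).$$

We call $S_n$ *free* if its four entries satisfy no nontrivial relation.

**Proposition 5.** *$S_n$ is free if and only if $n\notin\mathsf H$.*

**Proof.** *The halting case.* Let $A=\langle a,b\rangle$. By (4), $PAP^{-1}\subset A$ for every positive word $P$ in $x,z$. If $(\rho,P,V)$ is a move from $C$ to $C'$, then (5) gives

$$[C']=(Pg_\rho P^{-1})\,[C]\,(Vh_\rho V^{-1}). \tag{6}$$

Hence $[C]\in Ac_nA$ for every configuration $C$ of the run.

Suppose that $n\in\mathsf H$ and that $S_n$ is free. The run contains a move from some $C$ to itself. By (6), the element $Pg_\rho P^{-1}$ lies in $A\cap[C]A[C]^{-1}$. It is nontrivial, because $g_\rho$ is a nonempty positive word in $a,b$. Since $[C]\in Ac_nA$, this intersection is conjugate to $A\cap c_nAc_n^{-1}$. The latter is trivial when $S_n$ is free, a contradiction.

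*The non-halting case.* Suppose $n\notin\mathsf H$. We build a 2-complex $Z$ whose directed edges are labeled by generators of $G$.

Take a left copy and a right copy of the set of positive words in $x,z$ as vertices. In each copy, join $P$ to $Pt$ by an edge labeled $t$, for $t\in\{x,z\}$. Attach loops labeled $a$ and $b$ at every vertex. For each configuration $C_j=(P,s,V)$ of the run, add an edge labeled $s$ from the left copy of $P$ to the right copy of $V$.

By Lemma 3(a) this graph is *folded*: no two edges with the same label leave the same vertex or enter the same vertex. So a path is determined by its label and the vertex that it visits at any one given step.

Each relator (4) labels a closed path at each vertex, and we attach a 2-cell along each of these paths. For each move $(\rho,P,V)$ of the run, the relator (5) labels a closed path at the left copy of $P$. We attach a 2-cell along it as well. With the left copy of $\epsilon$ as base point, reading labels defines a homomorphism $\pi_1(Z)\to G$.

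*The fundamental group of $Z$.* Let $Z_0$ consist of the four loops at the two copies of $\epsilon$ and the embedded path labeled $c_n$ that joins these two vertices. We obtain $Z$ from $Z_0$ in three stages.

1. Add the remaining edges of the two trees.
2. In order of increasing length of $P$, add the loop $e$ at $Pt$ together with the cell (4) at $P$.
3. In order of increasing $j$, add the edge of $C_{j+1}$ together with the cell of the move $C_j\to C_{j+1}$.

In stages 2 and 3 the new cell runs over the new edge exactly once. So every step is an elementary expansion, and $\pi_1(Z)=\pi_1(Z_0)$. This group has a free basis that maps to $S_n$. It therefore suffices to show that $\pi_1(Z)\to G$ is injective.

*No cell is missing.* We claim that a path whose label is more than $3/4$ of a cyclic permutation of a relator runs along the boundary of a 2-cell for that relator.

For a relator (4), the path reads at least one letter of $u_{t,e}^{-1}$, on a loop at some vertex $P$. The cell (4) at $P$ reads that letter on the same loop. Since the graph is folded, the whole path follows the boundary of this cell.

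For a relator (5), the omitted part has length less than $(2\ell+\kappa)/4<\ell$. The two bracketed words are separated on both sides by padding words of length $\ell$. So the path reads one bracketed word in full.

Suppose it reads $psv^{-1}$. The edge labeled $s$ belongs to a configuration of the run, and the adjacent tree edges show that this configuration has the form $(Pp,s,Vv)$. Thus $(\rho,P,V)$ is a move that starts on the run. If the path reads the other bracketed word, we find in the same way a move that ends on the run. In both cases Lemma 3(b) shows that the cell of this move is in $Z$. Since the graph is folded, the path follows its boundary. This proves the claim. Reversing paths gives the same claim for inverses of relators.

*Injectivity.* Suppose the kernel is nontrivial, and take a shortest based loop that represents a nontrivial element of it. The loop does not backtrack, so its label is nonempty and freely reduced. By F3 and the claim, the loop runs along more than $3/4$ of the boundary of a 2-cell. Pushing it across that cell shortens it, a contradiction. ∎

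Let $X_n$ be the directed graph with vertex set $G$ and an edge $(g,j)$ from $g$ to $gy_j$, for each $g\in G$ and $j=1,\dots,4$. It is a disjoint union of Cayley graphs of $\langle S_n\rangle$. Proposition 5 says that

$$X_n\text{ is a forest}\iff n\notin\mathsf H. \tag{7}$$

By F3 the element $a$ is nontrivial and has infinite order. So every component of $X_n$ is infinite.

### 3.3 A 4-manifold with prescribed intersections

For an oriented 4-manifold $M$, let $\operatorname{rad}(M;\Bbbk)$ be the set of classes in $H_2(M;\Bbbk)$ whose intersection number with every class in $H_2(M;\mathbb Z)$ is zero.

**Lemma 6.** *From $n$ one can compute a triangulated compact oriented 4-manifold $N$ with nonempty boundary and $\pi_1(N)=G$, whose universal cover satisfies*

$$H_3(\widetilde N)=0,\qquad \operatorname{rad}(\widetilde N;\Bbbk)\cong H_1(X_n;\Bbbk).$$

**Proof.** Add $y_1,\dots,y_4$ to the presentation of $G$ as new generators, together with the four relations that define them. The resulting presentation complex $Y$ is still aspherical.

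Take five copies of $S^2\times D^2$, with oriented core spheres $E,\Sigma_1,\dots,\Sigma_4$. Plumb each $\Sigma_j$ with $E$ twice, once with each sign. The result is homotopy equivalent to a wedge of four circles and the five spheres. The $j$th circle leaves $E$ at the negative intersection point with $\Sigma_j$, runs through $\Sigma_j$, and returns at the positive point. We label it $y_j$.

Attach an oriented 1-handle for each original generator of $G$. The manifold obtained is a regular neighborhood of a 2-complex, and its fundamental group is free on the generators of $Y$. By general position, every loop can be pushed off the 2-complex and then into the boundary. So we can represent the relators of $Y$ by disjoint embedded circles in the boundary. Attach 2-handles along these circles, with any framings, and call the result $N$.

The construction is effective. The circles, their regular neighborhoods and the gluing maps are finite simplicial data in suitable subdivisions. They exist, and the required properties can be checked, since conjugacy in a free group is decidable. An exhaustive search therefore finds them.

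The manifold $N$ is homotopy equivalent to the wedge of $Y$ and the five spheres. Hence $\pi_1(N)=G$ and $H_3(\widetilde N)=0$, and $H_2(\widetilde N;\Bbbk)$ is free on the lifts of the spheres. Denote these lifts by $E_g$ and $\Sigma_{g,j}$, for $g\in G$. We index them so that $\Sigma_{g,j}$ meets $E_g$ negatively and $E_{gy_j}$ positively. There are no other intersections, and all the normal bundles are trivial.

Consider a finite sum

$$\xi=\sum_g\phi(g)E_g+\sum_{g,j}\omega(g,j)\Sigma_{g,j},$$

and regard $\omega$ as a 1-chain in $X_n$. Then

$$\xi\cdot\Sigma_{g,j}=\phi(gy_j)-\phi(g),\qquad \xi\cdot E_g=(\partial\omega)(g).$$

So $\xi$ is in the radical exactly when $\phi$ is constant on each component of $X_n$ and $\omega$ is a cycle. The components are infinite and $\phi$ has finite support, so the first condition means $\phi=0$. ∎

### 3.4 Reflection

By F4 we may subdivide $N$ so that the triangulation $T$ of $\partial N$ is flag-no-square. Such a subdivision can again be found by search. Let $\widetilde T$ be the lifted triangulation of $\partial\widetilde N$. It is locally finite, and $G$ acts freely on its vertices with finitely many orbits.

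The complex $\widetilde T$ is also flag-no-square. Indeed, the covering map is injective on the set of neighbors of each vertex. So cliques and embedded 4-cycles project injectively, and the simplices that fill their images lift.

Let $W$ be the right-angled Coxeter group with one generating involution for each vertex of $\widetilde T$, where adjacent vertices commute. Let $D_v\subset\partial\widetilde N$ be the closed dual 3-cell of the vertex $v$. For $p\in\widetilde N$, let $W_p$ be the finite subgroup generated by $\{v:p\in D_v\}$. Define

$$U=(W\times\widetilde N)/\sim,\qquad (w,p)\sim(w',p)\iff w^{-1}w'\in W_p.$$

This is the reflection construction of Davis (1983); see Davis (2008, Section 11.1). The space $U$ is a 4-manifold without boundary, and it is a locally finite union of the *chambers* $w\widetilde N$. The group $W\rtimes G$ acts on it properly and cocompactly, by $(w,g)[w',p]=[w\,g(w'),gp]$.

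Let $T^0$ be the vertex set of $T$. Define a homomorphism $W\rtimes G\to(\mathbb Z/2)^{T^0}$ that kills $G$ and sends each vertex of $\widetilde T$ to the basis element of its image in $T$. **We define $\Gamma_n$ to be its kernel.**

**Lemma 7.** *The group $\Gamma_n$ is torsion-free and hyperbolic.*

**Proof.** Since $G$ is torsion-free, an element of finite order in $W\rtimes G$ lies in $W$. If it is nontrivial, it is conjugate to the product of the vertices of a simplex of $\widetilde T$. These vertices have distinct images in $T$, so the element is not in $\Gamma_n$.

Since $\Gamma_n$ has finite index, it remains to show that $W\rtimes G$ is hyperbolic. We apply F6 to its action on the Cayley graph of $W$. The vertex stabilizers are the conjugates of $G$. The edge stabilizers have order two, and there are finitely many edge orbits.

*The graph is fine.* Take an embedded cycle of length $k$ through an edge labeled $v$, and let $\Theta$ be its set of labels. The subgroup generated by $\Theta$ is the free product of the subgroups generated by the components of the subgraph of $\widetilde T$ induced on $\Theta$. An embedded cycle in the Cayley graph of a free product uses only one factor. So $\Theta$ is connected, and it lies within distance $k$ of $v$ in $\widetilde T$. By local finiteness, there are only finitely many such cycles through the given edge.

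*The graph is hyperbolic.* It is the 1-skeleton of the Davis complex of $W$, which is a CAT(0) cube complex. Suppose it contains an isometrically embedded grid with sides of length five. In each square, opposite edges have the same label, and the two labels are adjacent in $\widetilde T$. So every horizontal label is adjacent to every vertical label.

The horizontal labels form a geodesic word of length five. A geodesic word in pairwise commuting generators has no repeated letter, and cliques in $\widetilde T$ have at most four vertices. Hence two horizontal labels are distinct and nonadjacent. The same is true of two vertical labels. These four vertices form a 4-cycle with no diagonal, a contradiction. Now F5 applies. ∎

**Proposition 8.** *The group $\Gamma_n$ is one-ended, a finite presentation of it can be computed from $n$, and*

$$H^2(\Gamma_n;\Bbbk\Gamma_n)\cong\bigoplus_{w\in W}H_1(X_n;\Bbbk).$$

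**Proof.** *Topology of $U$.* For $w\in W$, let $\operatorname{In}(w)$ be the set of generators $v$ for which $wv$ is shorter than $w$. We use two standard facts (Davis, 2008, Chapter 4). If $w\ne1$, then $\operatorname{In}(w)$ spans a simplex. If a set $\Theta$ of generators is disjoint from $\operatorname{In}(w)$, then $|ww'|=|w|+|w'|$ for every $w'\in\langle\Theta\rangle$.

Each element of $W$ has finitely many geodesic spellings. So we can enumerate $W$ as $w_1=1,w_2,\dots$ in such a way that every element comes after all proper prefixes of its geodesic spellings.

The chambers that contain the point $[w_k,p]$ are those indexed by $w_kW_p$. If $p\in D_v$ for some $v\in\operatorname{In}(w_k)$, then $w_kv$ indexes an earlier one. Otherwise $w_k$ is a prefix of every element of $w_kW_p$, so none is earlier. Thus, for $k\ge2$, the chamber $w_k\widetilde N$ meets the union of the earlier chambers in a copy of

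$$\bigcup_{v\in\operatorname{In}(w_k)}D_v .$$

This set is a regular neighborhood of a simplex in a 3-manifold, so it is a 3-ball.

By van Kampen's theorem and the Mayer–Vietoris sequence, $U$ is simply connected, and in positive degrees its homology is the direct sum of the homology of the chambers. Cycles in different chambers can be pushed into the interiors of those chambers, where they are disjoint. On a single chamber the intersection pairing is that of $\widetilde N$, up to sign. Lemma 6 now gives

$$H_3(U)=0,\qquad \operatorname{rad}(U;\Bbbk)\cong\bigoplus_{w\in W}H_1(X_n;\Bbbk). \tag{8}$$

*Presentation and ends.* Since $\Gamma_n$ is torsion-free, it acts freely on $U$. So $\Gamma_n=\pi_1(Q)$ for the closed manifold $Q=U/\Gamma_n$. This manifold consists of $2^{|T^0|}$ copies of $N$, glued along the dual cells of $T$ by the same rule as above. We can therefore compute a finite cell structure on $Q$ and read off a presentation.

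By Poincaré duality, $H^1(\Gamma_n;\mathbb Z\Gamma_n)\cong H^1_c(U)\cong H_3(U)=0$. The group $\Gamma_n$ contains $G$, so it is infinite. Hence it has one end.

*Second cohomology.* A classifying space for $\Gamma_n$ is obtained from $Q$ by attaching cells of dimension at least three. This gives Hopf's exact sequence

$$0\to H^2(\Gamma_n;\Bbbk\Gamma_n)\to H^2(Q;\Bbbk\Gamma_n)\to\operatorname{Hom}_{\Gamma_n}\big(\pi_2(Q),\Bbbk\Gamma_n\big).$$

Here $H^2(Q;\Bbbk\Gamma_n)=H^2_c(U;\Bbbk)$ and $\pi_2(Q)=H_2(U)$. The last map sends a class $\psi$ to the homomorphism $\eta\mapsto\sum_\gamma\psi(\gamma^{-1}\eta)\gamma$. So its kernel consists of the compactly supported classes that vanish on all of $H_2(U)$.

Poincaré duality identifies $H^2_c(U;\Bbbk)$ with $H_2(U;\Bbbk)$, and it identifies evaluation with intersection. The kernel is therefore $\operatorname{rad}(U;\Bbbk)$, and (8) completes the proof. ∎

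## 4. Complexity Analysis

We now determine the difficulty of the following problem: given a presentation of a one-ended hyperbolic group $\Gamma$, decide whether $\check H^1(\partial\Gamma)\neq0$.

### 4.1 Lower Bound

**Theorem 9.** *There is an algorithm that, given $n\ge1$, outputs a finite presentation of a torsion-free one-ended hyperbolic group $\Gamma_n$ such that, for every nonzero commutative ring $\Bbbk$,*

$$\check H^1(\partial\Gamma_n;\Bbbk)\cong\begin{cases}0,& n\notin\mathsf H,\\[2pt] \bigoplus_{\mathbb N}\Bbbk,& n\in\mathsf H.\end{cases}$$

*Consequently, no algorithm decides whether $\check H^1(\partial\Gamma;\Bbbk)$ vanishes for torsion-free one-ended hyperbolic groups $\Gamma$. There is not even a procedure that halts exactly when it vanishes.*

**Proof.** By Lemma 7, Proposition 8 and F1, the module $\check H^1(\partial\Gamma_n;\Bbbk)$ is a direct sum of countably infinitely many copies of $H_1(X_n;\Bbbk)$. The first homology of a countable graph is a free module of at most countable rank. It is zero exactly when the graph is a forest. The formula now follows from (7).

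A procedure that halts exactly when the cohomology vanishes would enumerate the complement of $\mathsf H$. This contradicts F2. ∎

### 4.2 Upper Bound

Let $\Gamma$ be any one-ended hyperbolic group. Rips complexes are contractible at all scales above an explicit function of the hyperbolicity constant (Bridson and Haefliger, 1999, III.Γ.3). So by F8 we can compute a generating set for which the flag complex $\mathcal R$ of the Cayley graph is contractible. By F1, every class in $\check H^1(\partial\Gamma)$ is represented by a finitely supported 2-cocycle on $\mathcal R$.

**Lemma 10.** *One can compute integers $K$ and $L$ with the following properties.*

*(i) For every $g$ there is a $g'$ with $|g'|=|g|+K+1$ and $d(g,g')\le3K+1$.*

*(ii) If $d(g,h)\le6K+3$ and $|g|\le|h|\le|g|+1$, then $g$ and $h$ are joined by a path of length at most $L$ whose vertices have norm at least $|g|-K$.*

**Proof.** Take $K$ from F7. For (i), move from $g$ to a geodesic ray in at most $K$ steps, and follow the ray for at most $2K+1$ steps. For (ii), replace $h$ if necessary by a neighbor of norm $|g|$, and apply F7 with $M=6K+4$. So suitable integers exist.

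ShortLex normal forms are geodesic. Hence adjacency, and each relation $|g|\le|h|+k$, is recognized by a synchronous automaton. For fixed $K$ and $L$, both (i) and (ii) are first-order sentences in these relations. By F8 we can test pairs $(K,L)$ until one succeeds. ∎

Since $\mathcal R$ is contractible, a further search finds an integer $F$ such that every closed edge path through $1$ of length at most $L+6K+3$ bounds a 2-chain in $B(F)$.

**Lemma 11.** *Let $\zeta$ be a 2-cocycle supported in $B(R)$. If $\zeta$ is the coboundary of a finitely supported cochain, then it is the coboundary of a cochain supported in $B(R+F+1)$.*

**Proof.** Write $\zeta=\delta\psi$ with $\psi$ finitely supported, and put $R_1=R+F+1$. Let $O$ be the subgraph induced on the vertices of norm at least $R_1$. We first show that $\psi(\gamma)=0$ for every closed edge path $\gamma$ in $O$.

Let $R'\ge R_1$ be the least norm of a vertex of $\gamma$. For each vertex $g$ of $\gamma$, choose $g'$ as in Lemma 10(i), and a geodesic from $g$ to $g'$. If $g$ and $h$ are consecutive on $\gamma$, then $d(g',h')\le6K+3$, and the norms of $g'$ and $h'$ differ by at most one. By Lemma 10(ii), they are joined by a path of length at most $L$ whose vertices have norm at least $R'+1$. These paths form a closed path $\gamma'$.

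The cycle $\gamma-\gamma'$ is a sum of closed paths of length at most $L+6K+3$, each through a vertex of $\gamma$. Each of them bounds a 2-chain whose vertices have norm at least $R_1-F>R$. The cocycle $\zeta$ vanishes on these chains, so $\psi(\gamma)=\psi(\gamma')$. Repeating this step moves the path off the support of $\psi$. Hence $\psi(\gamma)=0$.

It follows that $\psi=\delta\phi$ on $O$ for some integer-valued function $\phi$ on the vertices of $O$. Take a ball that contains $B(R_1)$ and the support of $\psi$. Since $\Gamma$ has one end, all but finitely many vertices lie in a single component of the complement of this ball. The function $\phi$ is constant on that component.

Subtract this constant from $\phi$, and extend $\phi$ by zero outside $O$. Then $\psi-\delta\phi$ has coboundary $\zeta$ and vanishes on every edge of $O$. So it is supported in $B(R_1)$. ∎

> **Algorithm 1: Search for a nonzero class**
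>
> Input: a presentation of a one-ended hyperbolic group.
>
> 1. Compute the generating set that defines $\mathcal R$, and the integers $K$, $L$ and $F$.
> 2. For $R=1,2,\dots$, carry out Steps 3 and 4.
> 3. Compute a basis of the group of 2-cocycles of $\mathcal R$ supported in $B(R)$.
> 4. For each basis element $\zeta$, test whether $\delta\psi=\zeta$ has an integer solution supported in $B(R+F+1)$. If it has none, output $\zeta$ and stop.

**Theorem 12.** *Given a presentation of a one-ended hyperbolic group $\Gamma$ and a finitely supported 2-cocycle on $\mathcal R$, one can decide whether the cocycle represents zero in $\check H^1(\partial\Gamma)$. Algorithm 1 halts if and only if $\check H^1(\partial\Gamma)\ne0$.*

**Proof.** Steps 3 and 4 involve finite systems of linear equations over $\mathbb Z$, so they are effective. By Lemma 11, the test in Step 4 decides whether $\zeta$ represents zero. If there is a nonzero class, it has a representative supported in some $B(R)$. At that radius at least one basis element represents a nonzero class. ∎

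Theorems 9 and 12 show that nonvanishing of $\check H^1(\partial\Gamma)$ is $\Sigma_1$-complete on the class of one-ended hyperbolic groups. They also show that the first nonzero class can appear arbitrarily late.

**Corollary 13.** *When $\check H^1(\partial\Gamma)\ne0$, let $R^*$ be the least radius of a ball about $1$ that supports a cocycle representing a nonzero class. No total computable function of the presentation is an upper bound for $R^*$.*

**Proof.** Otherwise we could stop Algorithm 1 at that bound and decide vanishing, contrary to Theorem 9. ∎

## 5. Discussion

We have shown that Epstein's question has a negative answer in degree one, and we have located the vanishing problem exactly. The obstruction differs from the familiar undecidability of membership in subgroups of hyperbolic groups (Rips, 1982). Here every individual class can be tested, and what cannot be decided is whether a nonzero class exists.

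We did not try to minimize the dimension of the examples. A hyperbolic group of cohomological dimension two always has $H^2(\Gamma;\mathbb Z\Gamma)\neq0$. Our construction uses 4-manifolds, and it does not settle the problem for groups of dimension three.

Epstein also asked about recognizing boundaries that have the cohomology of a 2-sphere. Our results do not address that question or its analogue for higher-dimensional spheres. The construction above detects whether an equivariant intersection form is injective. To use it for recognizing Poincaré duality groups, one would need to control whether the form is invertible. We do not know whether invertibility of square matrices over the integral group ring of a hyperbolic group is decidable.
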